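\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sg}{\mathsf g}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\title{Lipschitz Regularity and Its Failure\\ in Autonomous Multidimensional Variational Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether scalar local minimizers of
\[
u\mapsto\int_\Omega f(u,\nabla u)\dd x\,,\qquad \Omega\subset\R^N,
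\]
are locally Lipschitz when $f$ is uniformly elliptic in the gradient and only Borel in $u$. This is classical for $N=1$. We prove that it is true for $N=2$ and false for every $N\ge4$. For $N\ge8$ it is false even for the two-phase Dirichlet integral with two constant matrices, so the Alt--Caffarelli--Friedman theorem does not extend to different operators. The planar result rests on an estimate valid in all dimensions: the square root of the (shifted) DuBois-Reymond function belongs to $W^{1,2}_{\rm loc}$. It is obtained by averaging translates of the subgraph of $u$. We also show that the Bellman equation with two operators has solutions which are not $C^{2,1}$ when $N\ge4$. The case $N=3$ remains open; there we prove that minimizers are $C^{0,1/2}$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper concerns gradient bounds for minimizers of functionals which do not involve the spatial variable, but depend on the unknown in an arbitrarily rough way. Such functionals describe media whose properties switch when the state crosses a threshold, and they include two-phase free boundary problems. Lipschitz continuity is the best regularity one can expect for them, and it is the usual starting point for the study of the free boundary.

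For simple integrals the picture is complete. Clarke and Vinter \cite{CV} proved that minimizers of autonomous superlinear problems are Lipschitz. The regularity and convexity required of the Lagrangian were later removed \cite{AAB,DF}. The reason is the DuBois-Reymond identity
\begin{equation}\label{eq:DBR}
u'f_\xi(u,u')-f(u,u')=\text{const},
\end{equation}
which expresses invariance under translations and contains no derivative of $f$ with respect to $u$.

In higher dimensions we consider
\begin{equation}\label{eq:E}
E_U(u)=\int_U f(u,\nabla u)\dd x\,,\qquad U\subset\Omega\subset\R^N.
\end{equation}
If $f$ has quadratic growth, minimizers are H\"older continuous \cite{GG84}. If $f$ is also uniformly elliptic and suitably H\"older continuous in $u$, their gradients are H\"older continuous \cite{GG83}. Neither result uses autonomy. With a measurable dependence on $x$, the gradient is only slightly better than square integrable \cite{Mey}. The question is whether a measurable dependence on $u$ is harmless, as it is for $N=1$.

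The basic model is the two-phase functional
\begin{equation}\label{eq:two}
u\mapsto\int A(u)\nabla u\cdot\nabla u\dd x\,,\qquad A(t)=\begin{cases}A_+&\text{if }t>0,\\ A_-&\text{if }t\le0,\end{cases}
\end{equation}
where $A_\pm$ are constant, symmetric and positive definite. One may add a multiple of $|\{u>0\}|$. Two equations are closely related to it \cite{AM,BE,KLS}:
\begin{equation}\label{eq:eqs}
\dv(A(u)\nabla u)=0\qquad\text{and}\qquad \min\{L_+v,L_-v\}=0\,,\quad L_\pm=\dv(A_\pm\nabla\,\cdot\,)\,.
\end{equation}
For proportional matrices, the Lipschitz continuity of $u$ follows from the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, see also \cite{KLS}. For two different operators, Caffarelli, De Silva and Savin \cite{CDS} proved Lipschitz continuity in the plane, for general transmission laws, and deduced that $v\in C^{2,1}$ there. When $N\ge3$, their theorem cannot hold for every transmission law, and the monotonicity formula holds only with a worse exponent \cite{CDS,ST}. To our knowledge, the question has remained open in every dimension $N\ge3$ for minimizers of \eqref{eq:two} and for both equations \eqref{eq:eqs}. A similar question, for two exponents in place of two matrices, is raised in \cite{CKS}.

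Our purpose is to answer the question for \eqref{eq:E} in all dimensions but three. The tool is the lifting to subgraphs, by which Borowski, Bousquet, Chlebicka, Lledos and Miasojedow \cite{BBCLM} exclude the Lavrentiev gap for Lagrangians that are not convex in $u$.

\medskip
\noindent{\bf Main results.} Throughout, $f:\R\times\R^N\to[0,\infty)$ is Borel and $f(t,\cdot)\in C^1(\R^N)$ for every $t$. We assume that there are $0<\lambda\le\Lambda$ and $\kappa\ge0$ such that, for all $t,\xi,\xi_0$,
\begin{equation}\label{H}\tag{$H$}
\begin{gathered}
\lambda|\xi-\xi_0|^2\le f(t,\xi)-f(t,\xi_0)-f_\xi(t,\xi_0)\cdot(\xi-\xi_0)\le\Lambda|\xi-\xi_0|^2,\\
f(t,0)\le\kappa\,,\qquad f_\xi(t,0)=0\,.
\end{gathered}
\end{equation}
A function $u\in W^{1,2}_{\rm loc}(\Omega)$ is a \emph{local minimizer} if $E_U(u)\le E_U(v)$ for every open $U\Subset\Omega$ and every $v\in u+W^{1,2}_0(U)$. We begin with the planar case.

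\begin{theorem}\label{th:plane}
Let $N=2$ and let $f$ satisfy \eqref{H}. Then every local minimizer $u$ is locally Lipschitz. For concentric balls $B_{R/2}\subset B_{2R}\Subset\Omega$,
\[
\|\nabla u\|^2_{L^\infty(B_{R/2})}\le C(\lambda,\Lambda)\Big(R^{-2}\int_{B_{2R}}|\nabla u|^2\dd x+\kappa\Big).
\]
\end{theorem}

Unlike in \cite{CDS}, every level $t$ may carry its own nonlinear operator. In high dimensions, two linear operators already destroy the conclusion.

\begin{theorem}\label{th:eight}
Let $N=8$, $A_+=\diag(\frac52I_4,I_4)$ and $A_-=\diag(I_4,\frac52I_4)$. Then \eqref{eq:two} has a nonzero local minimizer in $\R^8$ which is positively homogeneous of degree $\alpha\in(0.95,1)$. In particular, for every $N\ge8$ some functional of the form \eqref{eq:two} has a local minimizer which is not locally Lipschitz.
\end{theorem}

If the two phases are allowed to be nonlinear, the dimension can be lowered.

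\begin{theorem}\label{th:four}
Let $N\ge4$. There are $2$-homogeneous functions $F^\pm:\R^N\to[0,\infty)$ such that the Lagrangian equal to $F^+(\xi)$ for $t>0$ and to $F^-(\xi)$ for $t\le0$ satisfies \eqref{H} and has a local minimizer in $\R^N$ which is not locally Lipschitz.
\end{theorem}

A part of \eqref{eq:DBR} survives in every dimension. Set
\[
P(t,\xi):=f_\xi(t,\xi)\cdot\xi-f(t,\xi)\,.
\]
Applying \eqref{H} to the pair $(0,\xi)$, we find
\begin{equation}\label{eq:P}
\lambda|\xi|^2\le P(t,\xi)+f(t,0)\le\Lambda|\xi|^2.
\end{equation}
The following estimate is the main step towards Theorem~\ref{th:plane}.

\begin{theorem}\label{th:DBR}
Let $N\ge2$, let $f$ satisfy \eqref{H}, and let $u$ be a local minimizer. Then $Q:=\sqrt{P(u,\nabla u)+\kappa}$ belongs to $W^{1,2}_{\rm loc}(\Omega)$, and for $B_{2R}\Subset\Omega$,
\[
\int_{B_{3R/2}}|\nabla Q|^2\dd x\le\frac{C(N,\lambda,\Lambda)}{R^2}\int_{B_{2R}}|\nabla u|^2\dd x\,.
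\]
Consequently, $\nabla u\in L^{2N/(N-2)}_{\rm loc}(\Omega)$ if $N\ge3$, and $u\in C^{0,1/2}_{\rm loc}(\Omega)$ if $N=3$.
\end{theorem}

Let us comment on these statements.
\begin{enumerate}
\item The exponents in Theorem~\ref{th:DBR} do not depend on $\Lambda/\lambda$, in contrast with those of \cite{GG84,Mey}.
\item The gradient itself need not be continuous or weakly differentiable, see Example~\ref{ex:matrix}.
\item We do not know whether minimizers are Lipschitz when $N=3$. For the special case \eqref{eq:two}, the dimensions $3\le N\le7$ remain open.
\end{enumerate}

When minimality is not required, the ansatz behind Theorem~\ref{th:eight} works in $\R^4$, by an elementary argument.

\begin{theorem}\label{th:Bellman}
Let $N\ge4$ and $\alpha\in(0,1)$. There are diagonal positive definite matrices $A_\pm$, a weak solution $u\in W^{1,2}_{\rm loc}(\R^N)$ of the first equation in \eqref{eq:eqs}, and a solution $v\in C^{2,\alpha}_{\rm loc}(\R^N)$ of the second one, such that $u\notin C^{0,\beta}_{\rm loc}$ and $v\notin C^{2,\beta}_{\rm loc}$ for every $\beta\in(\alpha,1]$.
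\end{theorem}

\noindent{\bf Methods.} The functional \eqref{eq:E} is neither convex nor differentiable. The method of difference quotients is therefore unavailable, both in the Euler--Lagrange equation and in the form of a comparison with averages of translates of $u$. In \cite{BBCLM}, following \cite{Bou} and the parametric formulation of \cite{DM}, the lack of convexity is overcome in three moves. One replaces $u$ by the indicator function $1_u$ of its subgraph, on which the energy is convex. One convolves $1_u$ in $x$ only and applies the Jensen inequality. Finally one returns to functions by taking level sets.

We apply these three moves to a minimizer, and we keep the deficit in the Jensen inequality. A localized translation of size $\ve$ costs $O(\ve^2)$, and the level sets cannot have less energy than $u$. Hence the deficit is $O(\ve^2)$. Since the convolution does not mix different values of $t$, the deficit controls the variance of $\nabla u$ \emph{along the level sets of $u$}. We obtain that, on balls of radius $\ve$, the gradient is a function of $u$ up to an error of mean square $O(\ve^2)$. This is a derivative-free relative of the inequality of Sternberg and Zumbrun \cite{SZ}; localized translations are used in a similar spirit in \cite{SV}. The missing direction is supplied by the conservation law for translations, from which any function of $u$ can be subtracted by means of a null Lagrangian. This gives Theorem~\ref{th:DBR}.

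In the plane, Theorem~\ref{th:DBR} shows that $u$ is Lipschitz on almost every circle. We pass to the interior by comparison with one-dimensional minimizers. The argument is a variant of Rad\'o's lemma on saddle surfaces \cite{Rad}; comparison with planar solutions is also central in \cite{CDS}.

The counterexamples vanish on the cone $\{|x'|=|x''|\}\subset\R^m\times\R^m$, familiar from \cite{BDG,Mor}. Related cones occur in the one-phase problem \cite{DJ,Hong}. Their existence is a question about an ordinary differential equation, and the difficulty is minimality. For $m=4$ we use the convexity of the lifted energy from the dual side, as in \cite{ABD,BF}, and write down a calibration of the subgraph. For $m=2$ we perturb a uniformly convex integrand which is singular on $\{|\xi'|=|\xi''|\}$. Here we are guided by Mooney's one-homogeneous minimizer \cite{Moo}. Near such an integrand, an arbitrarily weak dependence on $u$ pushes the homogeneity below one, and the Hardy inequality absorbs the resulting loss of convexity.

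\medskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:ex} contains examples and Section~\ref{sec:prel} preliminaries. The averaging of subgraphs is carried out in Section~\ref{sec:av}, and the planar comparison in Section~\ref{sec:planar}. The singular minimizers are built in Section~\ref{sec:hom}. The theorems are proved in Section~\ref{sec:proofs}, and two auxiliary lemmas are left to the Appendix.

\section{Examples}\label{sec:ex}

Table~\ref{tab} summarizes what is now known.

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
& minimizers under \eqref{H} & minimizers of \eqref{eq:two} & equations \eqref{eq:eqs}\\
\midrule
$N=2$ & yes (Theorem~\ref{th:plane}) & yes (Theorem~\ref{th:plane}, cf.\ \cite{CDS}) & yes \cite{CDS}\\
$N=3$ & open & open & open\\
$4\le N\le7$ & no (Theorem~\ref{th:four}) & open & no (Theorem~\ref{th:Bellman})\\
$N\ge8$ & no & no (Theorem~\ref{th:eight}) & no\\
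\bottomrule
\end{tabular}
\caption{Is $u$ always locally Lipschitz (and $v$ locally $C^{2,1}$)?}\label{tab}
\end{table}

\begin{example}\label{ex:matrix}
Let $f(t,\xi)=A(t)\xi\cdot\xi+V(t)$, where $A$ and $V$ are Borel, $A$ is symmetric, $\lambda I\le A\le\Lambda I$ and $0\le V\le\kappa$. Then \eqref{H} holds, and $Q^2=A(u)\nabla u\cdot\nabla u-V(u)+\kappa$. If $V=0$, any $w=w(x_1)$ with $w'=A_{11}(w)^{-1/2}$ is a local minimizer, by \eqref{eq:planar-cal} and Lemma~\ref{lem:null} below. Its gradient is merely bounded and measurable, while $Q\equiv1$.
\end{example}

\begin{example}
Take the matrices and the minimizer $u$ of Theorem~\ref{th:eight}, and add $|\{v>0\}|$ to the energy of $v$. Let $v_M$ minimize the resulting Alt--Caffarelli--Friedman functional in $B_1$ with boundary values $Mu$. Then $E_{B_1}(v_M/M)\le E_{B_1}(u)+|B_1|M^{-2}$, where $E$ is \eqref{eq:two}. By lower semicontinuity and the uniqueness in Proposition~\ref{prop:eight}, $v_M/M\rightharpoonup u$ in $W^{1,2}(B_1)$ as $M\to\infty$. Hence no estimate $\|\nabla v\|_{L^\infty(B_{1/2})}\le C(1+\|\nabla v\|_{L^2(B_1)})$ holds for minimizers of this functional either.
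\end{example}

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

For a local minimizer $u$ we write $\sigma:=f_\xi(u,\nabla u)$. Assumption \eqref{H} implies
\[
\lambda|\xi|^2\le f(t,\xi)\le\Lambda|\xi|^2+\kappa\,,\qquad |f_\xi(t,\xi)-f_\xi(t,\xi_0)|\le2\Lambda|\xi-\xi_0|\,.
\]
Thus $u$ is a quasi-minimizer of $\int(|\nabla u|^2+1)\dd x$, and so it is locally H\"older continuous \cite{GG84}. We use the continuous representative. The function $u(x_0+Rx)/R$ is a local minimizer for $f(Rt,\xi)$, which satisfies \eqref{H} with the same constants. We may therefore work on balls of unit size.

\subsection{Subgraphs and null Lagrangians}

Let $U$ be a bounded open set. For a Borel function $w:U\to\R$, let $1_w$ be the indicator function of $\{(x,t)\in U\times\R:t\le w(x)\}$. Let $\fm_w$ be the image of the Lebesgue measure under $x\mapsto(x,w(x))$. By the Fubini theorem, $D_t1_w=-\fm_w$. For $w\in W^{1,1}(U)$ we have, by \cite[Lemma~5.2]{BBCLM} and the area formula,
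\begin{equation}\label{eq:D1}
D1_w=(\nabla w(x),-1)\,\fm_w\,.
\end{equation}

\begin{lemma}\label{lem:null}
Let $b:\R\to\R^N$ be Borel and $w\in W^{1,2}(U)$.
\begin{enumerate}
\item[(i)] If $b$ is bounded and $\tilde w\in w+W^{1,2}_0(U)$, then $\int_Ub(w)\cdot\nabla w\dd x=\int_Ub(\tilde w)\cdot\nabla\tilde w\dd x$.
\item[(ii)] If $b(w)\in L^2(U)$ and $\eta\in C_c^\infty(U)$, then $\int_U(b(w)\cdot\nabla w)\nabla\eta\dd x=\int_U(b(w)\cdot\nabla\eta)\nabla w\dd x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be bounded, with primitive $\mathcal B$. By the chain rule, $\partial_j(\mathcal B_i(w))=b_i(w)\partial_jw$. Then (i) holds since $\mathcal B(\tilde w)-\mathcal B(w)\in W^{1,2}_0$. Both sides of (ii) equal $-\int\nabla^2\eta\,\mathcal B(w)\dd x$. For unbounded $b$, truncate and use dominated convergence.
\end{proof}

\section{Averaging the subgraphs}\label{sec:av}

In this section and the next one, $f$ satisfies \eqref{H} and $u$ is a local minimizer.

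\subsection{The cost of a translation}

Let $U\Subset\Omega$, $\eta\in C^\infty_c(U)$ and $h\in\R^N$ with $|h|\,\|\nabla\eta\|_\infty\le\frac12$. Then $\mathcal T_h(x):=x+\eta(x)h$ is a diffeomorphism of $U$. We set $u_h:=u\circ\mathcal T_h^{-1}$, which agrees with $u$ outside the support of $\eta$.

\begin{lemma}\label{lem:cost}
We have
\begin{gather}
\int_U\big(f(u,\nabla u)\nabla\eta-(\sigma\cdot\nabla\eta)\nabla u\big)\dd x=0\,,\label{eq:Noether}\\
E_U(u_h)\le E_U(u)+2\Lambda|h|^2\int_U|\nabla u|^2|\nabla\eta|^2\dd x\,.\label{eq:cost}
\end{gather}
\end{lemma}

\begin{proof}
The Jacobian of $\mathcal T_h$ is $j=1+h\cdot\nabla\eta\ge\frac12$, and $(\nabla u_h)\circ\mathcal T_h=\nabla u-j^{-1}(h\cdot\nabla u)\nabla\eta$. A change of variables and the upper bound in \eqref{H} give
\[
E_U(u_h)\le\int_U\Big(j\,f(u,\nabla u)-(h\cdot\nabla u)\,\sigma\cdot\nabla\eta+2\Lambda|h|^2|\nabla u|^2|\nabla\eta|^2\Big)\dd x\,.
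\]
Since $E_U(u_h)\ge E_U(u)$ for all small $h$, the part of the right-hand side which is linear in $h$ vanishes. This proves both assertions.
\end{proof}

\subsection{The gain in the Jensen inequality}

\begin{proposition}\label{prop:gain}
Let $B_2\Subset\Omega$. For every sufficiently small $\ve>0$ there is a Borel map $\bar\xi:B_2\times\R\to\R^N$ such that the function
\[
V_\ve(x):=\frac1{|B_\ve|}\int_{B_\ve(x)}\big|\nabla u(y)-\bar\xi(x,u(y))\big|^2\dd y
\]
satisfies $\int_{B_{3/2}}V_\ve\dd x\le C(N,\lambda,\Lambda)\,\ve^2\int_{B_2}|\nabla u|^2\dd x$.
\end{proposition}

\begin{proof}
Let $U=B_2$ and fix $\eta\in C_c^\infty(U)$ equal to $1$ on $B_{7/4}$. Let $\pi$ be the uniform probability on $B_\ve$, and $M:=\sup_U|u|$.

\smallskip\noindent{\bf Step 1. The averaged subgraph.} Set
\[
v:=\int1_{u_h}\dd\pi(h)\,,\qquad \fm:=\int\fm_{u_h}\dd\pi(h)\,.
\]
On $B_{3/2}\times\R$, the function $v$ is the convolution of $1_u$ with $\pi$ in the variable $x$. Let $\bar\xi\in L^2(\fm)$ be a Borel version of the conditional mean of $\nabla u_h(x)$ given $(x,u_h(x))$. That is,
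\begin{equation}\label{eq:cond}
\iint\phi(x,u_h)\cdot\big(\nabla u_h-\bar\xi(x,u_h)\big)\dd x\dd\pi=0\qquad\text{for all }\phi\in L^2(\fm;\R^N)\,.
\end{equation}
By \eqref{eq:D1}, $Dv=(\bar\xi,-1)\,\fm$. We use the lower bound in \eqref{H} with $\xi_0=\bar\xi(x,u_h)$ and integrate. The linear term disappears by \eqref{eq:cond}, so
\begin{equation}\label{eq:Jensen}
\int E_U(u_h)\dd\pi\ge\int f(t,\bar\xi)\dd\fm+\lambda\iint|\nabla u_h-\bar\xi(x,u_h)|^2\dd x\dd\pi\,.
\end{equation}

\noindent{\bf Step 2. Level sets.} For $\ell\in(0,1)$, let $u^\ell(x):=\sup\{t:v(x,t)>\ell\}\in[-M,M]$. Since $v$ is non-increasing in $t$, the indicator function of $\{v>\ell\}$ equals $1_{u^\ell}$ a.e. The coarea formula \cite[Theorem~3.40]{AFP} gives
\[
Dv=\int_0^1D1_{u^\ell}\dd\ell\,,\qquad |Dv|=\int_0^1|D1_{u^\ell}|\dd\ell\,.
\]
The last component of the first identity reads $\fm=\int_0^1\fm_{u^\ell}\dd\ell$. In particular $\bar\xi(\cdot,u^\ell)\in L^2(U)$ for a.e.\ $\ell$.

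Let $n:=(\bar\xi,-1)/\sqrt{1+|\bar\xi|^2}$. Since $n\cdot Dv=|Dv|$, the two identities force $D1_{u^\ell}=n\,|D1_{u^\ell}|$ for a.e.\ $\ell$. The last component of this measure is $-\fm_{u^\ell}$, hence $D_x1_{u^\ell}=\bar\xi\,\fm_{u^\ell}$. We test with $\varphi(x)\chi(t)$, where $\varphi\in C_c^\infty(U)$ and $\chi\in C_c^\infty(\R)$ equals $1$ on $[-M,M]$. This shows that $u^\ell\in W^{1,2}(U)$ and $\nabla u^\ell=\bar\xi(\cdot,u^\ell)$. Moreover $u^\ell=u$ outside the support of $\eta$. By minimality,
\begin{equation}\label{eq:round}
\int f(t,\bar\xi)\dd\fm=\int_0^1E_U(u^\ell)\dd\ell\ge E_U(u)\,.
\end{equation}

\noindent{\bf Step 3. Conclusion.} By \eqref{eq:cost}, \eqref{eq:Jensen} and \eqref{eq:round}, the last integral in \eqref{eq:Jensen} is at most $C\ve^2\int_U|\nabla u|^2\dd x$. For $x\in B_{3/2}$ we have $u_h(x)=u(x-h)$, so this integral dominates $\int_{B_{3/2}}V_\ve\dd x$.
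\end{proof}

\section{Comparison with one-dimensional minimizers}\label{sec:planar}

Fix $P_0>0$ and $t_0\in\R$. For $t\in\R$ and a unit vector $e$, the function $k\mapsto P(t,ke)$ is continuous on $[0,\infty)$. By strict convexity it increases strictly from $-f(t,0)\le0$ to $+\infty$. Let $k(t,e)>0$ be the solution of $P(t,ke)=P_0$. It is Borel in $t$ and continuous in $e$, and by \eqref{eq:P},
\begin{equation}\label{eq:k}
P_0/\Lambda\le k(t,e)^2\le(P_0+\kappa)/\lambda\,.
\end{equation}
We define
\[
\tau_e(t):=\int_{t_0}^t\frac{\dd t'}{k(t',e)}\,,\qquad\Phi_e(x):=\tau_e(u(x))-e\cdot x\,.
\]
Each $\tau_e$ is bi-Lipschitz, and $\Phi_e(x)$ is continuous in $(e,x)$.

\begin{lemma}\label{lem:max}
For every open $O\Subset\Omega$, the maximum and the minimum of $\Phi_e$ on $\overline O$ are attained on $\partial O$.
\end{lemma}

\begin{proof}
Suppose that $\max_{\partial O}\Phi_e<c<\max_{\overline O}\Phi_e$, and let $U:=O\cap\{\Phi_e>c\}$. The function $w(x):=\tau_e^{-1}(e\cdot x+c)$ satisfies $\nabla w=k(w,e)e$ a.e., and $u-w\in W^{1,2}_0(U)$. With $b(t):=f_\xi(t,k(t,e)e)$, assumption \eqref{H} gives
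\begin{equation}\label{eq:planar-cal}
f(t,\xi)\ge b(t)\cdot\xi-P_0+\lambda|\xi-k(t,e)e|^2,
\end{equation}
with equality for $\xi=k(t,e)e$. By Lemma~\ref{lem:null}(i),
\[
E_U(u)\ge E_U(w)+\lambda\int_U|\nabla u-k(u,e)e|^2\dd x\,.
\]
By minimality the last integral vanishes, so $\nabla\Phi_e=0$ a.e.\ in $U$. Then $(\Phi_e-c)_+\in W^{1,2}_0(O)$ is zero, a contradiction. The minimum is treated in the same way.
\end{proof}

\begin{proposition}\label{prop:Rado}
Let $N=2$ and $B_\rho\Subset\Omega$. Suppose that $u|_{\partial B_\rho}$ is $M$-Lipschitz with respect to arc length, where $M>0$ and $M^2\ge\kappa$. Then $u$ is $C(\lambda,\Lambda)M$-Lipschitz in $B_{\rho/2}$.
\end{proposition}

\begin{proof}
We may assume that $\rho=1$. Let $t_0$ be a value of $u$ on $\partial B_1$.

\smallskip\noindent{\bf Step 1. Choice of $P_0$.} Lemma~\ref{lem:max} and \eqref{eq:k} with $P_0=M^2$ give $|u-t_0|\le CM$ in $\overline B_1$. We now take $P_0=KM^2$. By \eqref{eq:k}, we can choose $K=K(\lambda,\Lambda)$ so large that, for every $e$, the function $\tau_e(u)$ is bounded by $\frac18$ on $\overline B_1$ and is $\frac14$-Lipschitz on $\partial B_1$. Then $|\Phi_e|\le\frac58$ in $B_{1/2}$.

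\smallskip\noindent{\bf Step 2. Connectedness.} Let $|c|\le\frac58$. On $\partial B_1$ we have $\Phi_e>c$ where $e\cdot x<-\frac34$, and $\Phi_e<c$ where $e\cdot x>\frac34$. On each of the two remaining arcs, the tangential derivative of $e\cdot x$ has modulus at least $\sqrt7/4$, so $\Phi_e$ is strictly monotone there. Hence $\{\Phi_e>c\}\cap\partial B_1$ is an arc containing $-e$, and $\{\Phi_e<c\}\cap\partial B_1$ is an arc containing $e$. By Lemma~\ref{lem:max}, every component of $\{\Phi_e>c\}\cap\overline B_1$ or of $\{\Phi_e<c\}\cap\overline B_1$ meets $\partial B_1$. Both sets are therefore path connected.

\smallskip\noindent{\bf Step 3. A winding number.} Let $x_1,x_2\in B_{1/2}$. We claim that $\Phi_e(x_1)\le\Phi_e(x_2)$ for some $e$. Suppose not, and let $c_e$ be the mean of $\Phi_e(x_1)$ and $\Phi_e(x_2)$. By Step 2 there are paths $\gamma^\pm:[0,1]\to\overline B_1$ such that $\gamma^+$ joins $x_1$ to $-e$ in $\{\Phi_e>c_e\}$, and $\gamma^-$ joins $x_2$ to $e$ in $\{\Phi_e<c_e\}$. Let $W(e)$ be the total change of the argument of $\gamma^+-\gamma^-$.

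This number does not depend on the paths. Indeed, $\gamma^+(a)-\gamma^-(a')\ne0$ on the whole square $[0,1]^2$. So $W(e)$ is the change of argument of $x_1-\gamma^-$ plus that of $\gamma^+-e$. The latter depends only on the endpoints, since $\gamma^+-e$ stays in the half-plane $\{y:y\cdot e<0\}$. Thus $W(e)$ is independent of $\gamma^+$, and symmetrically of $\gamma^-$.

For $\tilde e$ close to $e$ we may use the same paths, prolonged along $\partial B_1$ to $-\tilde e$ and $\tilde e$. Therefore $\vartheta\mapsto W(\cos\vartheta,\sin\vartheta)-\vartheta$ is locally constant on $\R$. This contradicts the periodicity of the first term, and proves the claim.

For the direction $e$ so obtained, $\tau_e(u(x_1))-\tau_e(u(x_2))\le|x_1-x_2|$. By \eqref{eq:k}, $u(x_1)-u(x_2)\le CM|x_1-x_2|$.
\end{proof}

\section{Homogeneous minimizers}\label{sec:hom}

\subsection{The ansatz}

For $x=(x',x'')\in\R^m\times\R^m$ we write
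\[
r=|x'|,\quad s=|x''|,\quad z=s/r,\quad e'=(x'/r,0),\quad e''=(0,x''/s),\quad Sx=(x'',x'),\quad Jx=(x',-x'')\,.
\]
Let $C_+=\{r>s\}$, $C_-=\{r<s\}$ and $\Gamma=\{r=s\}$. A \emph{profile} is a function $g\in C^2([0,1])$ which is a smooth function of $z^2$ near $0$, is positive on $[0,1)$ and vanishes at $1$. Given a profile and $\alpha>0$, we set
\begin{equation}\label{eq:ansatz}
u=r^\alpha g(z)\quad\text{in }\overline C_+\,,\qquad u(x)=-u(Sx)\quad\text{in }C_-\,.
\end{equation}
In $C_+$ we have
\[
\nabla u=r^{\alpha-1}(p\,e'-q\,e'')\,,\qquad p:=\alpha g-zg',\quad q:=-g'.
\]
Since $p(1)=q(1)$, the function $u$ is $C^1$ away from the origin, and
\begin{equation}\label{eq:tangent}
J\nabla u=p(1)\,r^{\alpha-2}x\quad\text{on }\Gamma\setminus\{0\}\,,\quad\text{which is tangent to }\Gamma.
\end{equation}
Moreover $u\in W^{1,2}_{\rm loc}(\R^{2m})$. Our profiles come from the hypergeometric functions
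\[
\sg_{m,\alpha}(y):={}_2F_1\Big(-\frac\alpha2,\,1-\frac{m+\alpha}2;\,\frac m2;\,-y\Big)\,,\qquad y\ge0\,,
\]
whose properties are collected in Lemma~\ref{lem:hyp}.

\subsection{A calibration in dimension eight}

Let $m=4$, and let $E$ and $f$ be the functional \eqref{eq:two} and its Lagrangian, with $A_\pm$ as in Theorem~\ref{th:eight}. Take $\alpha\in(0.95,1)$ from Lemma~\ref{lem:hyp}(ii). Let $\gamma(\zeta)$ be the positive multiple of $\sg_{4,\alpha}(\frac52\zeta)$ for which $G:=-\gamma'$ satisfies $G(1)=1$. Define $u$ by \eqref{eq:ansatz} with $g(z)=\gamma(z^2)$. Then $\dv(A_+\nabla u)=0$ in $C_+$.

\begin{proposition}\label{prop:eight}
For every ball $B$ centred at $0$, the function $u$ is the unique minimizer of $E_B$ in $u+W^{1,2}_0(B)$.
\end{proposition}

\begin{proof}
We construct a field $\psi(x,t)\in\R^8$ and a function $c(x)$ such that, for $x\notin\Gamma$ and $t\neq0$,
\begin{equation}\label{eq:cal}
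\mathcal D(x,t,\xi):=f(t,\xi)-\partial_t\psi\cdot\xi-\dv_x\psi+c\ge0\,,
\end{equation}
with equality at $(t,\xi)=(u,\nabla u)$. In view of \eqref{eq:D1}, this says that the flux of $(\partial_t\psi,\,c-\dv_x\psi)$ is a linear functional supporting the lifted energy at $1_u$.

\smallskip\noindent{\bf Step 1. Definitions.} In $C_+$, let $\omega:=1-z^2\in(0,1]$ and
\[
Z:=-\frac2r\,e',\qquad X:=\nabla u-uZ\,,\qquad Y:=r^{\alpha-1}\big((2+2.2\,\omega)\,e'-5z\,e''\big),\qquad c:=A_+X\cdot X\,.
\]
Then $\dv Z=-|Z|^2$, $A_+Z=\frac52Z$, $A_-Z=Z$, and $\dv(A_+X)=-A_+Z\cdot X$. Let
\[
\theta(\tau):=\tfrac12\big((1+\tau)_+^2-1\big)\,,\qquad\Theta(x,t):=r^\alpha\theta(t/r^\alpha)\,,
\]
and
\[
\psi(x,t):=\begin{cases}2t\,A_+X+t^2A_+Z&\text{if }t\ge0,\\ 2\Theta\,Y+t^2Z&\text{if }t\le0.\end{cases}
\]
In $C_-$ we set $\psi(x,t):=S\psi(Sx,-t)$ and $c(x):=c(Sx)$. The energy is invariant under $v\mapsto-v\circ S$, so it suffices to check \eqref{eq:cal} in $C_+$. For $t>0$, the identities above give
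\begin{equation}\label{eq:square}
\mathcal D=A_+(\xi-X-tZ)\cdot(\xi-X-tZ)\,,
\end{equation}
which vanishes at $(u,\nabla u)$.

\smallskip\noindent{\bf Step 2. A lower bound on $c$.} By Lemma~\ref{lem:hyp}(ii), $G$ is concave and $G'(0)\le\frac5{24}G(0)$. Hence $G(0)\ge\frac{24}{29}$. At $\zeta=z^2$, concavity and an integration give
\[
G\ge1-0.175\,\omega\,,\qquad\gamma\ge\omega-0.0875\,\omega^2.
\]
We have $X=r^{\alpha-1}\big(((\alpha+2)\gamma+2\zeta G)\,e'-2zG\,e''\big)$. Since $\alpha\ge0.95$,
\[
(\alpha+2)\gamma+2\zeta G\ge2+0.6\,\omega+0.09\,\omega^2,\qquad 4\zeta G^2\ge4(1-\omega)(1-0.35\,\omega)\,.
\]
Therefore
\begin{equation}\label{eq:c}
r^{2-2\alpha}c\ge(10+6\,\omega+1.8\,\omega^2)+(4-5.4\,\omega+1.4\,\omega^2)=14+0.6\,\omega+3.2\,\omega^2.
\end{equation}

\noindent{\bf Step 3. The inequality for $t<0$.} Write $\theta'=\theta'(t/r^\alpha)\in[0,1]$. Then
\[
\partial_t\psi=2(\theta'Y+tZ)\,,\qquad\nabla_x\Theta=-\frac\alpha r(t\theta'-\Theta)\,e',\qquad-2\Theta=r^\alpha(1-\theta'^2)\,.
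\]
Minimizing $\mathcal D$ in $\xi$, we obtain
\[
\mathcal D\ge c-\theta'^2A_-^{-1}Y\cdot Y-2\Theta\,(\dv Y+Y\cdot Z)+\frac{4+2\alpha}r\,(t\theta'-\Theta)\,Y\cdot e'.
\]
The last term is nonnegative, because $\theta$ is convex and $\theta(0)=0$. Thus
\[
\mathcal D\ge\theta'^2\big(c-A_-^{-1}Y\cdot Y\big)+(1-\theta'^2)\big(c+r^\alpha(\dv Y+Y\cdot Z)\big)\,.
\]
A direct computation gives
\begin{align*}
r^{2-2\alpha}A_-^{-1}Y\cdot Y&=(2+2.2\,\omega)^2+10(1-\omega)=14-1.2\,\omega+4.84\,\omega^2,\\
r^{2-\alpha}(\dv Y+Y\cdot Z)&=\alpha(2+2.2\,\omega)+4.4(1-\omega)-20\ge-13.7-2.31\,\omega\,.
\end{align*}
By \eqref{eq:c},
\[
r^{2-2\alpha}\mathcal D\ge\theta'^2(1.8\,\omega-1.64\,\omega^2)+(1-\theta'^2)(0.3-1.71\,\omega+3.2\,\omega^2)>0\,,
\]
since the last polynomial has negative discriminant.

\smallskip\noindent{\bf Step 4. The jump across $\Gamma$.} Let $\psi^\pm$ be the traces of $\psi$ from $C_\pm$. The normal $n=(e'-e'')/\sqrt2$ points into $C_+$. On $\Gamma$ we have $X=2r^{\alpha-1}(e'-e'')$. So for $t\le0$,
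\[
\sqrt2\,\psi^+\cdot n=14\,r^{\alpha-1}\Theta-\frac{2t^2}r\,,\qquad\sqrt2\,\psi^-\cdot n=14\,r^{\alpha-1}t+\frac{5t^2}r\,.
\]
Since $\Theta\le t+t^2/(2r^\alpha)$, we get $(\psi^+-\psi^-)\cdot n\le0$. By symmetry the same holds for $t\ge0$, and there is equality at $t=0$.

\smallskip\noindent{\bf Step 5. Conclusion.} Let $v\in u+W^{1,2}_0(B)$. Truncation at $\pm\sup_B|u|$ either leaves $v$ unchanged or lowers its energy, so we may assume that $v$ is bounded. We apply the divergence theorem to $\psi(x,v(x))$ on $(B\cap C_\pm)\setminus B_\delta$ and let $\delta\to0$. This is legitimate because the field is $O(|x|^{-1})$ and its gradient is $O(|x|^{-2}+|x|^{-1}|\nabla v|)$. By Step 4,
\[
\int_{B\setminus\Gamma}\dv\big(\psi(x,v)\big)\dd x\ge\int_{B\setminus\Gamma}\dv\big(\psi(x,u)\big)\dd x=E_B(u)+\int_Bc\dd x\,.
\]
Both $\nabla v$ and $\dv(\psi(x,v))$ vanish a.e.\ on $\{v=0\}$. Hence
\[
E_B(v)-E_B(u)\ge\int_{\{v\ne0\}}\mathcal D(x,v,\nabla v)\dd x+\int_{\{v=0\}}c\dd x\ge0\,.
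\]
If $E_B(v)=E_B(u)$, then $v>0$ a.e.\ in $B\cap C_+$ by Steps 2 and 3. By \eqref{eq:square}, $r^2(v-u)$ is constant there, and so $v=u$. The same holds in $B\cap C_-$.
\end{proof}

\subsection{A perturbation in dimension four}

Let $m=2$ and $D(\xi):=J\xi\cdot\xi$. For $\ve\in(0,\frac12)$, let $\chi$ be a smooth, even, convex function with $\chi(\tau)=|\tau|$ for $|\tau|\ge\ve$. For $|\mu|\le\frac1{20}$, set
\[
F_\mu(\xi):=|\xi|^2+\tfrac9{10}\,|\xi|^2\chi\big(D(\xi)/|\xi|^2\big)+\mu D(\xi)\,,\qquad F_\mu(0):=0\,.
\]
Writing $\chi$ as the maximum of its tangent lines, we get $F_\mu(\xi)=\max_\tau\big(a(\tau)|\xi'|^2+b(\tau)|\xi''|^2\big)$, where
\begin{equation}\label{eq:ab}
a-b=2\mu+\tfrac95\chi'(\tau)\,,\qquad a+b=2+\tfrac95\big(\chi(\tau)-\tau\chi'(\tau)\big)\in[2,2+2\ve]\,.
\end{equation}
The maximum is attained at $\tau=D(\xi)/|\xi|^2$, and for this $\tau$ we have $\nabla F_\mu(\xi)=2(a\xi',b\xi'')$. Since $\frac1{20}\le a,b\le3$, the function $F_\mu-\frac1{20}|\xi|^2$ is convex. Moreover $F_\mu$ is $2$-homogeneous and smooth away from $0$. So it satisfies \eqref{H} with $\lambda=\frac1{20}$, $\kappa=0$, and some $\Lambda$ depending on $\chi$. Below, a constant is called absolute if it does not depend on $\ve,\chi,\mu,\alpha$.

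\begin{lemma}\label{lem:profile}
There is an absolute constant $C_0$ with the following property. For every $\mu_1\in(0,\frac1{20}]$ there are $\ve$, $\mu\in(0,\mu_1)$, $\alpha\in(\frac12,1)$ and a profile $g$ such that
\begin{equation}\label{eq:g}
\|g\|_{C^2([0,1])}\le C_0\,,\qquad g(z)\ge\tfrac12(1-z)\,,
\end{equation}
and the function \eqref{eq:ansatz} satisfies $\dv\nabla F_\mu(\nabla u)=0$ in $C_+$.
\end{lemma}

\begin{proof}
{\bf Step 1. The equation.} Let $\mu\in[0,\mu_1]$, $\tau=(p^2-q^2)/(p^2+q^2)$, $\sA=a(\tau)p$ and $\sB=b(\tau)q$. Thus $(\sA,\sB)$ is the gradient of $\tilde F(p,q):=\frac12F_\mu(pe'+qe'')$. The equation in $C_+$ reads
\begin{equation}\label{eq:ode}
z\sA'+\sB'=\alpha\sA-\sB/z\,.
\end{equation}
Since $p'=(\alpha-1)g'+zq'$, the coefficient of $q'=-g''$ on the left-hand side is
\[
\mathcal F:=\nabla^2\tilde F(p,q)\,(z,1)\cdot(z,1)\ge\tfrac1{20}\,.
\]
So \eqref{eq:ode} is a regular second order equation for $g$ as long as $z>0$ and $p>0$. Where $\tau\ge\ve$, the coefficients $a,b$ are constant, with ratio $T=(1.9+\mu)/(0.1-\mu)\in[19,39]$. We let $g=g_{\alpha,\mu}$ be the solution equal to $\sg_{2,\alpha}(Tz^2)$ near $z=0$, see Lemma~\ref{lem:hyp}(i).

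\smallskip\noindent{\bf Step 2. Bounds for $\alpha=1$.} In Steps 2--4 we take $\alpha=1$. With $\mathsf H:=z\sA-\sB$, we have
\[
g=p-zq\,,\qquad p'=zq',\qquad q'=\mathsf H/(z\mathcal F)\,.
\]
Near $0$, $g=1-\frac T4z^2+O(z^4)$ and $\mathsf H=\frac a2z+O(z^3)>0$. While $\mathsf H>0$, both $p$ and $q$ increase, so $p\ge1$ and $q>0$. At a first positive zero of $\mathsf H$ we would have $p'=q'=0$ and thus $\mathsf H'=\sA>0$, which is impossible. Hence $\mathsf H>0$ and $0<q'\le20\sA\le60p$. By the Gronwall lemma, $g$ exists on $[0,1]$. It is concave and decreasing, and its $C^2$ norm is bounded by an absolute constant.

\smallskip\noindent{\bf Step 3. We have $g_{1,0}(1)>0$.} Otherwise $p\le q$ at $z=1$. Then $\tau\le0$, and $a\le b$ by \eqref{eq:ab}. This contradicts $\mathsf H(1)>0$.

\smallskip\noindent{\bf Step 4. We have $g_{1,\mu_1}(1)<0$ for small $\ve$.} Suppose that $g(1)\ge0$ along a sequence $\ve\to0$. Then $g>0$ on $[0,1)$ and $(q/p)'=q'g/p^2\ge0$. So $q\le p$ on $[0,1]$, and $\tau$ is nonnegative and non-increasing. By \eqref{eq:ab},
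\begin{equation}\label{eq:A-B}
\sA-\sB\ge(a-b)p\ge2\mu_1\,.
\end{equation}
If $\tau(\frac23)\ge\ve$, then $g=\sg_{2,1}(Tz^2)$ on $[0,\frac23]$. This is impossible, since $\frac49T>8$ and $\sg_{2,1}(8)<0$ by Lemma~\ref{lem:hyp}(iii). Hence $0\le p-q\le C\ve$ on $[\frac23,1]$.

As $(p-q)'=-(1-z)q'$, we get $\int_{2/3}^1(1-z)q'\dd z\le C\ve$. Together with $0<q'\le C$, this gives $\int_{2/3}^1q'\dd z\le C\sqrt\ve$. So $p$ and $q$ equal $p(1)+O(\sqrt\ve)$ on $[\frac23,1]$. By \eqref{eq:ab}, $\sA+\sB=2p(1)+O(\sqrt\ve)$ there.

Let $\Psi:=z(z\sA+\sB)$. By \eqref{eq:ode}, $\Psi'=3z\sA$. Using also \eqref{eq:A-B}, we find on $[\frac23,1]$
\[
\Psi+\tfrac13(1-z)\Psi'=2p(1)z+O(\sqrt\ve)\,,\qquad\Psi'\ge3z\,(p(1)+\mu_1)-O(\sqrt\ve)\,.
\]
Along a subsequence, $p(1)\to p_*$ and $\Psi\to\Psi_*$ weakly-$*$ in $W^{1,\infty}(\frac23,1)$. The limit solves $\Psi_*+\frac13(1-z)\Psi_*'=2p_*z$, so $\Psi_*=p_*(3z-1)+c_*(1-z)^3$ for some $c_*\in\R$. Then $\Psi_*'(1)=3p_*$, whereas $\Psi_*'\ge3z(p_*+\mu_1)$. This is a contradiction.

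\smallskip\noindent{\bf Step 5. Conclusion.} Fix $\ve$ as in Step 4. For $\alpha$ close to $1$, the solution $g_{\alpha,\mu}$ exists on $[0,1]$ and depends continuously on $(\alpha,\mu)$ in $C^2([0,1])$. Choose $\alpha<1$ so close to $1$ that $g_{\alpha,0}(1)>0>g_{\alpha,\mu_1}(1)$ and $\|g_{\alpha,\mu}-g_{1,\mu}\|_{C^2}\le1$ for all $\mu\in[0,\mu_1]$. Then $g:=g_{\alpha,\mu}$ vanishes at $1$ for some $\mu\in(0,\mu_1)$. Since $g(0)=1$ and $g''\le1$, we have $g\ge(1-z)(1-\frac z2)$. This gives \eqref{eq:g}.
\end{proof}

\begin{proposition}\label{prop:four}
Let $\mu_1$ be a sufficiently small absolute constant, and take $\ve,\mu,\alpha,g$ from Lemma~\ref{lem:profile}. Let $f(t,\cdot)=F_\mu$ for $t>0$ and $f(t,\cdot)=F_{-\mu}$ for $t\le0$. Then the function \eqref{eq:ansatz} is a local minimizer in $\R^4$.
\end{proposition}

\begin{proof}
Since $F_{-\mu}(\xi)=F_\mu(-S\xi)$, the field $\sigma=f_\xi(u,\nabla u)$ is divergence free in both $C_+$ and $C_-$. Its jump across $\Gamma$ is $4\mu J\nabla u$, which is tangential by \eqref{eq:tangent}. As $|\sigma|\le C|x|^{\alpha-1}$, we get $\dv\sigma=0$ in $\R^4$.

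Let $v=u+w$, with $w\in W^{1,2}_0(U)$ extended by zero. Since $\nabla v=0$ a.e.\ on $\{v=0\}$, we have a.e.
\[
f(v,\nabla v)=f(u,\nabla v)-2\mu\,\sgn(u)\,D(\nabla v)\,\mathbf 1_{\{uv<0\}}\,.
\]
The uniform convexity of $f(u,\cdot)$ and $\dv\sigma=0$ give
\begin{equation}\label{eq:pert}
E_U(v)-E_U(u)\ge\frac1{20}\int|\nabla w|^2\dd x-2\mu\int_{\{uv<0\}}\sgn(u)\,D(\nabla v)\dd x\,.
\end{equation}

Let $O:=C_+\cap\{v<0\}$ and $\mathcal R:=r^{\alpha-2}x$. By \eqref{eq:g} and $p(1)=q(1)$, in $C_+$ we have, with absolute constants,
\[
|\nabla u|\le Cr^{\alpha-1},\qquad|J\nabla u-p(1)\mathcal R|\le Cr^{\alpha-1}(1-z)\le Cu/r\,,\qquad|D(\nabla u)|\le Cr^{\alpha-2}u\,.
\]
Hence, by the Young inequality,
\[
D(\nabla v)=D(\nabla w)+2J\nabla u\cdot\nabla v-D(\nabla u)\le2|\nabla w|^2+2p(1)\,\mathcal R\cdot\nabla v+Cr^{\alpha-2}u\,.
\]
The field $\mathcal R$ is tangent to $\Gamma$ and $\dv\mathcal R=(\alpha+2)r^{\alpha-2}$. Therefore
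\[
\int_O\mathcal R\cdot\nabla v\dd x=\int_{C_+}\mathcal R\cdot\nabla\min(v,0)\dd x=(\alpha+2)\int_Or^{\alpha-2}|v|\dd x\,.
\]
On $O$ we have $|w|=u+|v|\ge\frac12r^\alpha(1-z)$. By Lemma~\ref{lem:Hardy},
\[
\int_OD(\nabla v)\dd x\le2\int|\nabla w|^2\dd x+C\int_Or^{\alpha-2}|w|\dd x\le C_1\int|\nabla w|^2\dd x\,,
\]
where $C_1$ is absolute. By symmetry, the integral of $-D(\nabla v)$ over $C_-\cap\{v>0\}$ has the same bound. So the right-hand side of \eqref{eq:pert} is nonnegative if $4C_1\mu_1\le\frac1{20}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proofs of Theorems~\ref{th:DBR} and~\ref{th:plane}}

\begin{proof}[Proof of Theorem~\ref{th:DBR}]
We may assume that $R=1$. Let $\varrho\in C_c^\infty(B_1)$ be a probability density with $|\nabla\varrho|^2\le C\varrho$, and let $\varrho_\ve=\ve^{-N}\varrho(\cdot/\ve)$. Take $\bar\xi$ and $V_\ve$ from Proposition~\ref{prop:gain}. Fix $x\in B_{3/2}$ with $V_\ve(x)<\infty$, and set
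\[
\eta(y):=\varrho_\ve(x-y)\,,\qquad b(t):=f_\xi(t,\bar\xi(x,t))\,.
\]
Then $|\sigma-b(u)|\le2\Lambda|\nabla u-\bar\xi(x,u)|$, so $b(u)\in L^2(B_\ve(x))$. By \eqref{eq:Noether} and then Lemma~\ref{lem:null}(ii),
\begin{align*}
\int P(u,\nabla u)\nabla\eta\dd y&=\int\big((\sigma\cdot\nabla u)\nabla\eta-(\sigma\cdot\nabla\eta)\nabla u\big)\dd y\\
&=\int\Big(\big((\sigma-b(u))\cdot\nabla u\big)\nabla\eta-\big((\sigma-b(u))\cdot\nabla\eta\big)\nabla u\Big)\dd y\,.
\end{align*}
The left-hand side is $-\nabla(\varrho_\ve*Q^2)(x)$. We have $|\nabla\eta|^2\le C\ve^{-N-2}\eta$, and $\lambda|\nabla u|^2\le Q^2$ by \eqref{eq:P}. The Cauchy--Schwarz inequality gives
\[
|\nabla(\varrho_\ve*Q^2)(x)|^2\le C\ve^{-2}\,V_\ve(x)\,(\varrho_\ve*Q^2)(x)\,.
\]
Thus $Q_\ve:=\sqrt{\varrho_\ve*Q^2+\ve}$ satisfies
\[
\int_{B_{3/2}}|\nabla Q_\ve|^2\dd x\le C\ve^{-2}\int_{B_{3/2}}V_\ve\dd x\le C\int_{B_2}|\nabla u|^2\dd x\,.
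\]
Since $Q_\ve\to Q$ in $L^2(B_{3/2})$, the estimate follows. The last assertions are the Sobolev and Morrey embeddings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plane}]
Let $R=1$ and $M^2:=\int_{B_2}|\nabla u|^2\dd x+\kappa$; we may assume that $M>0$. By Theorem~\ref{th:DBR} and \eqref{eq:P}, $\|Q\|_{W^{1,2}(B_{3/2})}\le CM$. By the Fubini theorem there is $\rho\in(1,\frac32)$ such that $\|Q\|_{W^{1,2}(\partial B_\rho)}\le CM$ and $u|_{\partial B_\rho}$ is absolutely continuous, with derivative bounded a.e.\ by $Q/\sqrt\lambda$. On a circle, $W^{1,2}$ embeds into $L^\infty$. So $u|_{\partial B_\rho}$ is $CM$-Lipschitz, and Proposition~\ref{prop:Rado} applies.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:eight}, \ref{th:four} and~\ref{th:Bellman}}

\begin{proof}[Proof of Theorems~\ref{th:eight} and~\ref{th:four}]
Propositions~\ref{prop:eight} and~\ref{prop:four} provide local minimizers in $\R^8$ and $\R^4$ with $u(x',0)=g(0)|x'|^\alpha$, $g(0)>0$ and $\alpha<1$. In higher dimensions, add the squares of the remaining derivatives to the Lagrangian, and let $u$ be independent of the new variables. Minimality is preserved, by the Fubini theorem.
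\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Bellman}]
It suffices to take $N=4$. Let $T$ be the first positive zero of $\sg_{2,\alpha}$, which exists by Lemma~\ref{lem:hyp}(iii). Let $A_+=\diag(TI_2,I_2)$ and $A_-=\diag(I_2,TI_2)$, and define $u$ by \eqref{eq:ansatz} with $g(z)=\sg_{2,\alpha}(Tz^2)$. The field $A(u)\nabla u$ is divergence free in $C_\pm$ and is $O(|x|^{\alpha-1})$. Its jump $(T-1)J\nabla u$ is tangent to $\Gamma$. So $u$ is a weak solution of the first equation in \eqref{eq:eqs}. Equivalently, $L_+u_+=L_-u_-$, where $u_\pm=\max(\pm u,0)$.

Since $\alpha+2$ is not an integer, the equation $L_-v=u_+$ has a solution which is homogeneous of degree $\alpha+2$. Indeed, after a linear change of variables, one inverts $\Delta_{\mathbb S^3}+(\alpha+2)(\alpha+4)$. By the Schauder estimates, $v\in C^{2,\alpha}_{\rm loc}$. The function $L_+v-u_-$ is annihilated by $L_-$ in $\R^4$, hence smooth. Being homogeneous of degree $\alpha$, it vanishes. Therefore $\min\{L_+v,L_-v\}=\min\{u_-,u_+\}=0$. Finally, $u=L_-v-L_+v$ is not $C^{0,\beta}$ near the origin for any $\beta>\alpha$.
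\end{proof}

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{lem:hyp}
Let $\alpha\in(0,1]$.
\begin{enumer}
\item[(i)] For every $T>0$, the function $r^\alpha\sg_{m,\alpha}(Ts^2/r^2)$ is annihilated by $T\Delta_{x'}+\Delta_{x''}$ in $\{r>0\}$.
\item[(ii)] For $\sg=\sg_{4,\alpha}$, the function $-\sg'$ is positive and concave on $[0,\infty)$, and $\sg''(0)/\sg'(0)\le\frac1{12}$. Moreover, $\sg_{4,\alpha}(\frac52)=0$ for some $\alpha\in(0.95,1)$.
\item[(iii)] The function $\sg_{2,\alpha}$ has a positive zero, and $\sg_{2,1}(8)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $\delta=y\frac{\rm d}{{\rm d}y}$, the equation for $r^\alpha\sg(Ts^2/r^2)$ is
\[
\delta\big(\delta+\tfrac m2-1\big)\sg+y\big(\delta-\tfrac\alpha2\big)\big(\delta+1-\tfrac{m+\alpha}2\big)\sg=0\,.
\]
This is the hypergeometric equation satisfied by $\sg_{m,\alpha}$.

(ii) The differentiation formula and Euler's integral \cite[15.5.2, 15.6.1]{DLMF} give
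\[
\sg'(0)=-\frac{\alpha(\alpha+2)}8\,,\qquad\sg''(y)=-\frac{\alpha^2(4-\alpha^2)}{96}\int_0^1(1+yt)^{\frac\alpha2-2}\dd\nu(t)\,,
\]
where $\nu$ is the Beta distribution with parameters $(1-\frac\alpha2,3+\frac\alpha2)$. So $-\sg''$ is positive and decreasing, and $\sg''(0)/\sg'(0)=\alpha(2-\alpha)/12$. Since $\sg''\ge-\frac1{32}$,
\[
\sg_{4,0.95}(\tfrac52)\ge1-\tfrac52\cdot\tfrac{0.95\cdot2.95}8-\tfrac{25}{256}>0.02\,.
\]
For $\alpha=1$, the measure $\nu$ has mean $\frac18$, so the integral is at least $1-\frac3{16}y$. Hence $\sg_{4,1}(y)\le1-\frac38y-\frac1{64}y^2+\frac1{1024}y^3$, which is less than $-0.01$ at $y=\frac52$. We conclude by continuity in $\alpha$.

(iii) In the same way, $\sg_{2,1}'(0)=-\frac14$ and $\sg_{2,1}''(y)=\frac1{32}\,{}_2F_1(\frac32,\frac32;3;-y)<\frac1{32}$ for $y>0$. So $\sg_{2,1}(8)<1-2+1=0$. For general $\alpha$, write the harmonic function $r^\alpha\sg_{2,\alpha}(s^2/r^2)$ as $|x|^\alpha\phi(\vartheta)$, where $\tan\vartheta=s/r$. Then $(\sin2\vartheta\,\phi')'=-\alpha(\alpha+2)\sin2\vartheta\,\phi$. If $\phi$ were positive on $[0,\frac\pi2)$, we would have $\phi'\le-c/\sin2\vartheta$ near $\frac\pi2$ for some $c>0$, and so $\phi\to-\infty$, a contradiction.
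\end{proof}

\begin{lemma}\label{lem:Hardy}
Let $m=2$, $\alpha\in(0,1)$, $w\in W^{1,2}(\R^4)$ and $\Sigma:=C_+\cap\{r^\alpha(1-z)\le2|w|\}$. Then
\[
\int_\Sigma r^{\alpha-2}|w|\dd x\le C\int_{\R^4}|\nabla w|^2\dd x
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
On $\Sigma\cap\{z\le\frac12\}$, the integrand is at most $4w^2/r^2$. Next, fix $x'$ and the direction of $x''$, and let $M$ be the supremum of $|w|$ on the segment $\frac r2<s<r$. The part of this segment lying in $\Sigma$ has length at most $2Mr^{1-\alpha}$. So the integral of $r^{\alpha-2}|w|$ over this part is at most
\[
\frac{2M^2}r\le C\int_{r/2}^r\Big(\frac{w^2}{r^2}+|\partial_sw|^2\Big)\dd s\,.
\]
On the segment, the polar Jacobian $s$ is comparable to $r$. Integrating over the segments, we bound the left-hand side by $C\int_{C_+}(w^2/r^2+|\nabla w|^2)\dd x$. It remains to use $2r^2\ge|x|^2$ in $C_+$ and the Hardy inequality $\int_{\R^4}w^2/|x|^2\dd x\le\int_{\R^4}|\nabla w|^2\dd x$.
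\end{proof}

\end{document}
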